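\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\Hd}{\mathscr{H}^{d-1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ric}{Ric}

\title[Multiplicity one and half-volume hypersurfaces]
{Multiplicity one for phase interfaces of bounded index and half-volume
constant mean curvature hypersurfaces in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Allen--Cahn equation, constant mean curvature, multiplicity one,
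min-max method}
\subjclass[2020]{Primary 53A10, Secondary 35J61, 49Q20, 58E05}

\begin{document}

\begin{abstract}
We prove, in every dimension, that solutions to the Allen--Cahn equation with a
chemical potential converge with multiplicity one wherever the limit potential
is not zero, provided that their energies and Morse indices are bounded. Thus
the hidden minimal interfaces allowed by the existing theory do not occur. As a
consequence, every closed manifold of dimension $d\geq 3$ with positive Ricci
curvature contains infinitely many constant mean curvature hypersurfaces that
bisect its volume, with singular sets of dimension at most $d-8$. The same
holds for generic metrics if $3\le d\le 7$. Mazurowski and Zhou proved these
existence results for $3\le d\le 5$. The proofs adapt the forcing term and the
penalization that Takasao used to construct volume preserving mean curvature
flows.
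\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d\geq2$, and put
$W(s):=(1-s^2)^2/2$. Given $\e>0$ and a function $f$ on $M$, called the chemical
potential, we consider the equation
\begin{equation}\label{ac}
\e\Delta u-\frac{W'(u)}{\e}+f=0\qquad\text{on } M
\end{equation}
and the energy
\[
E_\e(u):=\frac1\sigma\int_M\Big(\frac{\e|\nabla u|^2}{2}+\frac{W(u)}{\e}\Big)dx,
\qquad \sigma:=\int_{-1}^1\sqrt{2W(s)}\,ds=\frac43 .
\]
A constant $f$ arises as the Lagrange multiplier when $\int_Mu\,dx$ is
prescribed. As $\e\to0$, solutions with bounded energy converge along a
subsequence to $2\chi_U-1$ for a set $U$ of finite perimeter, and their energy
densities converge to a measure $\mu$. One expects that
\begin{equation}\label{expected}
\mu=\Hd\lfloor_{\partial^*U}\qquad\text{and}\qquad \vec h=\tfrac32 f\,\nu_U ,
\end{equation}
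where $\vec h$ is the mean curvature vector and $\nu_U$ is the inner unit
normal. The first identity can fail, because several transition layers can
collapse onto one hypersurface. The excess $\mu-\Hd\lfloor_{\partial^*U}$ is
called a hidden interface.

For minimizers, the convergence of the energy to the perimeter is due to Modica
\cite{Mo}. Hutchinson and Tonegawa \cite{HT} proved that $\mu$ has integer
density for general solutions, and unit density for local minimizers. Variable
potentials were treated in \cite{To1,RT}. For $f=0$ and bounded Morse index, the
regularity of the limit was proved by Tonegawa and Wickramasekera \cite{TW} and
Guaraco \cite{Gu}. Chodosh and Mantoulidis \cite{CM} obtained multiplicity one
in this case for $d=3$, when the metric is generic or has positive Ricci
curvature. For $f>0$ and bounded index, Bellettini and Wickramasekera \cite{BW}
showed that the limit is the sum of a hypersurface with prescribed mean
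curvature and a hidden minimal hypersurface with even multiplicity. They did not
exclude the second part, and their existence theorem needs a further argument to
get around it. Bellettini and Workman \cite{BWo} excluded it for mountain pass
solutions with constant $f$ in positive Ricci curvature, and Mantoulidis
\cite{Ma} assumed its absence to obtain lower bounds for the spectrum. To our
knowledge, it has remained open whether a bound on the index alone excludes it.

This question is an obstacle to the construction of constant mean curvature
(CMC) hypersurfaces with prescribed enclosed volume. In analogy with Yau's
problem for minimal hypersurfaces, Mazurowski and Zhou asked whether a closed
manifold contains infinitely many CMC hypersurfaces which bisect its volume. In
\cite{MZ1} they applied the min-max method to \eqref{ac} for $3\le d\le7$. They
obtained half-volume CMC hypersurfaces together with possible hidden minimal
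components. Since these components might carry almost all of the energy, this
does not give infinitely many CMC hypersurfaces. In \cite{MZ2} they extended the
Almgren--Pitts theory of Zhou and Zhu \cite{ZZ} to penalized functionals, and
answered the question for $3\le d\le5$ when the metric is generic or has
positive Ricci curvature. That restriction on $d$ is tied to diameter estimates
for stable CMC hypersurfaces; see \cite{CHL,Mi} for recent work on such
hypersurfaces in low dimensions. The half-volume min-max values are studied
further in \cite{Tal,JZ}. We know of no such existence result for $d\geq8$.

\bigskip

Our starting point is the work of Takasao \cite{Tak} on the volume preserving
mean curvature flow. With $k(s):=s-s^3/3$ and $\alpha\in(0,1)$, he studied
\begin{equation}\label{tak}
\e\varphi_t=\e\Delta\varphi-\frac{W'(\varphi)}{\e}+\lambda\sqrt{2W(\varphi)},
\qquad
\lambda=\frac1{\e^\alpha}\int\big(k(\varphi_0)-k(\varphi)\big)dx .
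\end{equation}
Two features of \eqref{tak} matter here. First, the volume constraint is
replaced by a penalty, which vanishes in the limit because $\lambda$ can be
estimated by testing the equation with a vector field. Second, the forcing term
carries the factor $\sqrt{2W(\varphi)}$. Hence it becomes an additive term in
the equation for the function $r$ defined by $\varphi=\tanh(r/\e)$. In the
stationary case this equation reads
\begin{equation}\label{introR}
\Delta r+\lambda=\frac{2\varphi}{\e}\,(|\nabla r|^2-1).
\end{equation}
In \cite{Tak} this structure is used to prove $|\nabla r|\le1$ in every
dimension.

We use the same structure in the second variation. The left hand side of
\eqref{introR} does not change when a constant is added to $r$. Therefore the
second variation in this direction involves only $|\nabla r|^2-1$, and stability
forces this quantity to be of order $\e^2$ on average. Then the right hand side
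of \eqref{introR} is of order $\e$. This means that the layers do not interact,
and that each of them has mean curvature $\lambda$ with respect to its own
orientation. If $\lambda\neq0$, two layers with opposite orientations cannot
coincide on a set of positive measure. Since $W'$ is a cubic polynomial, an
exact change of the unknown brings \eqref{ac} to the form of \eqref{tak}, with
coefficients close to $1$. So the argument applies to \eqref{ac} itself.

\bigskip

Our first main result is that the first identity in \eqref{expected} holds on
$\{f\neq0\}$ for all $d\geq2$, whenever the Morse index is bounded (Theorem
\ref{main1}). No assumption is made on the metric or on the sign of $f$. Our
second main result is the existence of infinitely many half-volume CMC
hypersurfaces for all $d\geq3$ if $\Ric>0$, and for $3\le d\le7$ if the metric
is generic (Theorem \ref{main2}). We do not settle the question of Mazurowski
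and Zhou for arbitrary metrics.

Several other ingredients are borrowed. The factor $\sqrt{2W}$ appears earlier
in \cite{Go,BB}, and the function $r$ in \cite{Il1}. Volume penalties were used
in \cite{MSS,KK,MZ2}, and the estimate of the multiplier goes back to
\cite{BS,Ch}. Our change of the unknown is similar to that of \cite{LM}. For
$f=0$, the test function $1-u^2$ is known from the study of stable entire
solutions (see for instance \cite{Vi}). The use of an $L^2$-bound for the
curvature follows \cite{Hu,To2}, and the locality of the mean curvature was
applied to \eqref{ac} in \cite{RT}. The final counting argument is that of
Marques and Neves \cite{MN}.

\bigskip

The paper is arranged as follows. Section 2 contains the definitions and the
main results. In Section 3 we transform \eqref{ac} and derive the estimates that
follow from stability. In Section 4 we pass to the limit, keeping track of the
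orientation of the layers. The main theorems are proved in Section 5. Section 6
collects the remaining results that we quote, and a statement on generic
metrics.

\section{Preliminaries and main results}

\subsection{Notation and definitions}
We write $dx$ for the Riemannian measure, $|U|$ for the volume of $U\subset M$,
and $SM\subset TM$ for the unit sphere bundle. Sets of finite perimeter are
identified if they differ by a null set. For such a set $U$, we denote the
reduced boundary by $\partial^*U$ and its closure by $\partial U$. We refer to
\cite{Si} for varifolds, which always have dimension $d-1$. For a unit vector
$\nu$ and a vector field $X$, we put
$\dv_{\nu}X:=\dv X-\nu\cdot\nabla_\nu X$. If the first variation $\delta V$ of a
varifold $V$ is a Radon measure, the mean curvature vector $\vec h$ is defined
by writing the absolutely continuous part of $\delta V$ as $-\vec h\,\|V\|$.

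For a solution $u$ to \eqref{ac}, set
\[
Q_u(\phi):=\int_M\Big(\e|\nabla\phi|^2+\frac{W''(u)}{\e}\phi^2\Big)dx .
\]
The Morse index $\ind(u)$ is the maximal dimension of a subspace of $H^1(M)$ on
which $Q_u$ is negative definite. We call $u$ stable in an open set $O$ if
$Q_u\geq0$ on $C^1_c(O)$.

\begin{definition}\label{defcmc}
Let $d\geq3$. A closed set is called \emph{small} if its Hausdorff dimension is
at most $d-8$; for $d\le7$ this means that it is empty.
\begin{enumerate}
\item A \emph{minimal hypersurface} is the support of a non-zero stationary
integral varifold which, outside a small set, is a smooth embedded hypersurface.
\item Let $H\in\R$. A set $U$ of finite perimeter with $0<|U|<|M|$ is a
\emph{CMC set} with mean curvature $H$ if the following two conditions hold. The
unit density varifold of $\partial^*U$ has first variation
$-H\nu_U\,\Hd\lfloor_{\partial^*U}$. Outside a small set, $\partial U$ is
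locally a smooth embedded hypersurface or, only if $H\neq0$, the union of two
such hypersurfaces which meet tangentially.
\item A CMC set is \emph{half-volume} if $|U|=|M|/2$.
\end{enumerate}
\end{definition}

The hypersurface $\partial U$ determines a CMC set $U$ up to taking the
complement. So it makes no difference for our purposes whether we count sets or
hypersurfaces.

\subsection{Assumptions for the solutions}
Let $\e_i\to0$, and let $u_i,f_i\in C^\infty(M)$ satisfy \eqref{ac} with
$\e=\e_i$. We assume that for some $\Lambda>0$,
\begin{equation}\label{ass}
\|f_i\|_{C^1(M)}+E_{\e_i}(u_i)+\ind(u_i)\le\Lambda\qquad\text{for all } i .
\end{equation}
Let $\mu_i$ be the measure whose density is the integrand of $E_{\e_i}(u_i)$,
including the factor $1/\sigma$. Define the varifold $V_i$ by
\[
V_i(\phi):=\int_{\{\nabla u_i\neq0\}}\phi\big(x,(\nabla u_i)^\perp\big)\,d\mu_i .
\]
The following result does not need the bound on the index. The uniform bound for
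$|u_i|$ that it requires is contained in Lemma \ref{wells} below.

\begin{proposition}[See \cite{HT,To1,RT}, and {\cite[Section 3]{BW}} for
manifolds]\label{known}
After passing to a subsequence, the following hold.
\begin{enumerate}
\item $f_i\to f$ uniformly, and $u_i\to2\chi_U-1$ in $L^1(M)$ for a set $U$ of
finite perimeter.
\item $\e_i|\nabla u_i|^2/2-W(u_i)/\e_i\to0$ in $L^1(M)$.
\item $V_i$ converges to an integral varifold $V$, and $\mu_i\to\mu:=\|V\|$.
\end{enumerate}
\end{proposition}

We write $\mu=\theta\,\Hd\lfloor_\Sigma$, where $\Sigma$ is a countably
rectifiable Borel set and $\theta:\Sigma\to\N$.

\subsection{Main results}
The first theorem excludes hidden interfaces.

\begin{theorem}\label{main1}
Let $d\geq2$, assume \eqref{ass}, and let $f$, $U$, and $\mu$ be as in
Proposition \ref{known}. Then
\[
\mu\lfloor_{\{f\neq0\}}=\Hd\lfloor_{\partial^*U\cap\{f\neq0\}} .
\]
In particular, if $f$ has no zeros, then $E_{\e_i}(u_i)\to\Hd(\partial^*U)$.
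\end{theorem}

\begin{remark}
The bound on the index cannot be dropped. Let $M$ be a flat torus and $f_i=1$.
The equation $\e^2u''=W'(u)-\e$ has an orbit homoclinic to its equilibrium near
$-1$, and periodic orbits close to it. They give solutions that depend on one
variable, for which $U=\emptyset$ and $\theta=2$.
\end{remark}

\begin{remark}
Suppose that the $u_i$ are critical points of $E_{\e_i}$ under the constraint
$\int_Mu\,dx=m|M|$, where $|m|<1$, with bounded energy and bounded constrained
index. Then the multipliers $f_i$ are bounded, by the proof of Lemma
\ref{multiplier}, and \eqref{ass} holds. Hence either $f=0$ or there is no
hidden interface. This applies to stable constrained critical points, and to the
min-max solutions of \cite{MZ1} for our potential $W$.
\end{remark}

The second theorem concerns hypersurfaces which bisect the volume.

\begin{theorem}\label{main2}
Let $d\geq3$. There exist $C>0$ and a non-decreasing sequence
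$\{\ell_p\}_{p\in\N}$ with $C^{-1}p^{1/d}\le\ell_p\le Cp^{1/d}$ such that the
following hold.
\begin{enumerate}
\item[(a)] For every $p$ there is a half-volume CMC set $U_p$, with mean
curvature $H_p$, which satisfies one of the following.
\begin{enumerate}
\item[(a1)] $H_p\neq0$ and $\Hd(\partial^*U_p)=\ell_p$.
\item[(a2)] $H_p=0$, and $\partial U_p$ is contained in a minimal hypersurface
which is the support of a stationary integral varifold of mass $\ell_p$.
\end{enumerate}
\item[(b)] Suppose that every minimal hypersurface which contains the boundary
of a half-volume CMC set with $H=0$ is connected. Then $M$ contains infinitely
many half-volume CMC sets.
\item[(c)] The hypothesis of (b) holds if $\Ric>0$. If $3\le d\le7$, it also
holds for a residual set of smooth metrics, and for these metrics (a1) holds for
every $p$.
\end{enumerate}
\end{theorem}

\section{Pointwise and energy estimates}

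\subsection{Assumptions}
In Sections 3 and 4 we assume \eqref{ass} and the conclusions of Proposition
\ref{known}. In this section we omit the index $i$, so that $f$ stands for
$f_i$, and we suppose that $\e$ is small. The letter $C$ denotes constants which
do not depend on $i$.

\subsection{Pointwise estimates}
We first construct the solutions which replace the pure phases $\pm1$.

\begin{lemma}\label{wells}
There are smooth solutions $u_+$ and $u_-$ to \eqref{ac} such that
\begin{equation}\label{wellest}
\Big|u_\pm\mp1-\frac{\e f}{4}\Big|\le C\e^2,\qquad
|\nabla u_\pm|\le C\e,\qquad |\nabla^2u_\pm|\le C .
\end{equation}
Any other solution $u$ satisfies $u_-<u<u_+$.
\end{lemma}

\begin{proof}
We treat $u_+$. We have $W''\geq3$ on $[1-\Lambda\e,\infty)$. Hence
$1-\Lambda\e$ is a subsolution and $1+\Lambda\e$ is a supersolution, and there
is a smooth solution $u_+$ between them. The Bochner formula gives
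\[
\frac12\Delta|\nabla u_+|^2\geq\Big(\frac3{\e^2}-C\Big)|\nabla u_+|^2
-\frac\Lambda\e|\nabla u_+| .
\]
At a maximum point of $|\nabla u_+|$ this yields $|\nabla u_+|\le C\e$.
Therefore $F:=\e\Delta u_+=W'(u_+)/\e-f$ satisfies $|\nabla F|\le C$. By the
divergence theorem, the mean value of $F$ on any ball of radius $\e$ is $O(\e)$.
Thus $|F|\le C\e$, which gives the first estimate because $W''(1)=4$. We also
have $|\Delta u_+|\le C$ and $|\nabla\Delta u_+|\le C/\e$, and the oscillation
of $u_+$ on a ball of radius $\e$ is $O(\e^2)$. The Schauder estimate on such a
ball gives $|\nabla^2u_+|\le C$.

At a positive maximum of $u-u_+$ we would have
$0\geq\e^2\Delta(u-u_+)=W'(u)-W'(u_+)>0$. So $u\le u_+$, and the strong maximum
principle gives $u<u_+$ unless $u\equiv u_+$.
\end{proof}

If $u=u_+$ or $u=u_-$ for infinitely many $i$, then $\mu=0$ and
$\partial^*U=\emptyset$, and Theorem \ref{main1} is trivial. So we assume
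$u_-<u<u_+$ and define
\[
a:=\frac{u_++u_-}{2},\qquad\beta:=\frac{u_+-u_-}{2},\qquad
\lambda:=\frac{6a\beta}{\e},\qquad\varphi:=\frac{u-a}{\beta}\in(-1,1).
\]
By \eqref{wellest},
\begin{equation}\label{coef}
\begin{gathered}
\|a\|_{C^1}\le C\e,\qquad|\beta-1|\le C\e^2,\qquad|\nabla\beta|\le C\e,\qquad
|\nabla^2\beta|\le C,\\
\|\lambda\|_{C^1}\le C,\qquad|\lambda-\tfrac32f|\le C\e .
\end{gathered}
\end{equation}
We define $r$ by $\varphi=\tanh(r/\e)$, and we set
\[
N:=\nabla r,\qquad b:=\sqrt{2W(\varphi)}=1-\varphi^2,\qquad w:=|N|^2-\beta^2 .
\]
Then
\begin{equation}\label{grad}
\nabla\varphi=\frac b\e N,\qquad\nabla b=-\frac{2\varphi b}{\e}N .
\end{equation}

\begin{proposition}\label{transform}
We have
\begin{equation}\label{eqr}
\Delta r+\lambda+2\nabla\log\beta\cdot N=\frac{2\varphi}{\e}\,w .
\end{equation}
Moreover, for any $\zeta\in C^1(M)$,
\begin{equation}\label{second}
Q_u(\beta b\zeta)=\e\int_M\beta^2b^2|\nabla\zeta|^2dx
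+\frac2\e\int_M\beta^2b^3w\,\zeta^2dx .
\end{equation}
\end{proposition}

\begin{proof}
Let $\phi$ be any smooth function and $v:=a+\beta\phi$. Since $W'(s)=2s^3-2s$,
\[
W'(v)-\frac{1+\phi}2W'(u_+)-\frac{1-\phi}2W'(u_-)
=\beta^3W'(\phi)-6a\beta^2(1-\phi^2).
\]
Using the equations for $u_\pm$, we obtain
\[
\e\Delta v-\frac{W'(v)}\e+f
=\beta\Big\{\e\Delta\phi+2\e\nabla\log\beta\cdot\nabla\phi
-\beta^2\frac{W'(\phi)}\e+\lambda(1-\phi^2)\Big\}.
\]
The forcing term now has the form of \eqref{tak}. For $t\in\R$, take
$\phi=\phi_t:=\tanh((r+t)/\e)$ and write $v_t:=a+\beta\phi_t$. Then
\[
\e\Delta v_t-\frac{W'(v_t)}\e+f
=\beta(1-\phi_t^2)\Big\{\Delta r+\lambda+2\nabla\log\beta\cdot N
-\frac{2\phi_t}\e w\Big\}.
\]
For $t=0$ we have $v_0=u$, and \eqref{eqr} follows. Hence the right hand side
equals $2\e^{-1}\beta(1-\phi_t^2)(\varphi-\phi_t)w$. Differentiating at $t=0$,
we find that $z:=\beta b$ satisfies
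\[
\e\Delta z-\frac{W''(u)}\e z=-\frac2\e\beta b^2w .
\]
Now \eqref{second} follows from
$Q_u(z\zeta)=\int_M\{\e z^2|\nabla\zeta|^2-\zeta^2z(\e\Delta z-W''(u)z/\e)\}\,dx$.
\end{proof}

\begin{lemma}\label{bochner}
We have
\begin{equation}\label{boch}
\frac12\dv(b^2\nabla w)\geq b^2\Big\{\frac12|\nabla^2r|^2
+\frac{2b}{\e^2}|N|^2w-C(1+|N|^2)\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
By the Bochner formula, \eqref{eqr}, and \eqref{grad},
\[
\frac12\Delta w=|\nabla^2r|^2+\frac{2b}{\e^2}|N|^2w
+\frac{2\varphi}\e N\cdot\nabla w+R,
\]
where
\[
R:=\Ric(N,N)-N\cdot\nabla\lambda-2N\cdot\nabla(\nabla\log\beta\cdot N)
-\tfrac12\Delta\beta^2 .
\]
By \eqref{coef} and Young's inequality,
$R\geq-\frac12|\nabla^2r|^2-C(1+|N|^2)$. Finally, \eqref{grad} gives
$\frac12\dv(b^2\nabla w)=b^2(\frac12\Delta w-\frac{2\varphi}{\e}N\cdot\nabla w)$.
\end{proof}

\subsection{Energy estimates}
We use the two measures
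\[
dm_2:=\frac34\,\frac{b^2}\e\,dx,\qquad dm_3:=\frac{15}{16}\,\frac{b^3}\e\,dx .
\]
Note that $m_3\le\frac54m_2$. By \eqref{coef} and \eqref{grad},
\begin{equation}\label{compare}
\Big\|\sqrt\e\,\nabla u-\frac{b}{\sqrt\e}N\Big\|_{L^2(M)}
+\Big\|\sqrt{\frac{2W(u)}\e}-\frac b{\sqrt\e}\Big\|_{L^2(M)}\le C\sqrt\e .
\end{equation}
Hence \eqref{ass} and Proposition \ref{known}(2) imply
\begin{equation}\label{energy}
\int_M(1+|N|^2)\,dm_2\le C\qquad\text{and}\qquad
\int_M\big||N|^2-1\big|\,dm_2\to0 .
\end{equation}
Stability improves the second statement to the order $\e^2$, if we use the
weight $b^3$.

\begin{proposition}\label{stable}
Let $O$ be a geodesic ball, and suppose that $u$ is stable in the concentric
ball $O'$ of twice the radius. Then, with $C$ depending also on $O$,
\begin{align}
\int_O|w|\,dm_3&\le C\e^2,\label{est1}\\
\int_O|\Delta r+\lambda|\,dm_3&\le C\e,\label{est2}\\
\int_O|\nabla^2r|^2\,dm_2&\le C.\label{est3}
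\end{align}
\end{proposition}

\begin{proof}
Let $\gamma:\R\to[0,1]$ be a non-decreasing Lipschitz function which vanishes on
$(-\infty,0]$. Multiply \eqref{boch} by $\gamma(w)$ and integrate over $M$. The
left hand side is $-\frac12\int_Mb^2\gamma'(w)|\nabla w|^2dx\le0$. Let $\gamma$
increase to $\chi_{(0,\infty)}$. Since $|N|^2\geq\beta^2\geq\frac12$ on
$\{w>0\}$, we obtain from \eqref{energy} that
\begin{equation}\label{positive}
\int_Mw_+\,dm_3\le C\e^2 .
\end{equation}
Choose $\zeta\in C^1_c(O')$ with $0\le\zeta\le1$ and $\zeta=1$ on $O$. By
stability, \eqref{second} is non-negative. Together with \eqref{positive}, this
gives
\begin{equation}\label{negative}
\int_Mw_-\zeta^2dm_3\le C\int_Mw_+\,dm_3+C\e^2\int_M|\nabla\zeta|^2dm_2\le C\e^2 .
\end{equation}
This proves \eqref{est1}. The estimate \eqref{est2} follows from \eqref{est1},
\eqref{eqr}, \eqref{coef}, and \eqref{energy}.

Next multiply \eqref{boch} by $\zeta^2/\e$ and integrate. We have $|N|^2\le2$ on
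$\{w<0\}$, and $|\nabla w|\le2|N||\nabla^2r|+C$. Therefore
\[
\int_M|\nabla^2r|^2\zeta^2dm_2\le C+\frac C{\e^2}\int_Mw_-\zeta^2dm_3
+C\int_M\zeta|\nabla\zeta||N||\nabla^2r|\,dm_2 .
\]
By \eqref{negative}, \eqref{energy}, and Young's inequality, we obtain
\eqref{est3}.
\end{proof}

\section{Unit density of $\mu$}

From now on $f$ denotes the limit of the $f_i$. The quantities $N$, $r$, $m_2$,
and so on depend on $i$, and all limits are taken as $i\to\infty$.

\subsection{The oriented limit}
Let $n$ be a Borel choice of the unit normal to $\Sigma$.

\begin{lemma}\label{oriented}
After passing to a subsequence, there is a Radon measure $\widetilde V$ on $SM$
such that
\begin{equation}\label{Vtilde}
\int_M\phi(x,N)\,dm_2\to\widetilde V(\phi)
\end{equation}
for every continuous function $\phi$ on $TM$ with at most quadratic growth. It
has the form
\[
\widetilde V(\phi)=\int_\Sigma\big(\theta^+\phi(x,n)+\theta^-\phi(x,-n)\big)\,d\Hd,
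\]
where $\theta^\pm\geq0$ and
\begin{equation}\label{theta}
\theta^++\theta^-=\theta,\qquad|\theta^+-\theta^-|=\chi_{\partial^*U}
\qquad\Hd\text{-a.e. on }\Sigma .
\end{equation}
Moreover, $\Hd(\partial^*U\setminus\Sigma)=0$, and $2\theta^\pm$ are integer
valued.
\end{lemma}

\begin{proof}
The existence of $\widetilde V$, its concentration on $SM$, and \eqref{Vtilde}
follow from \eqref{energy}. Let $\phi$ be a continuous function on the Grassmann
bundle. The function $p\mapsto|p|^2\phi(x,p^\perp)$ is continuous and
homogeneous of degree two. So \eqref{compare} and Proposition \ref{known} give
\[
V(\phi)=\lim\frac1\sigma\int_M\e|\nabla u|^2\phi\big(x,(\nabla u)^\perp\big)dx
=\int_{SM}\phi(x,\nu^\perp)\,d\widetilde V .
\]
Since $V$ is rectifiable, $\widetilde V$ has the stated form, with
$\theta^++\theta^-=\theta$. Next, $N\,dm_2=\sigma^{-1}\nabla k(\varphi)\,dx$ and
$\sigma^{-1}k(\varphi)\to\chi_U-\frac12$ in $L^1(M)$. Hence
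\[
(\theta^+-\theta^-)\,n\,\Hd\lfloor_\Sigma=\nabla\chi_U
=\nu_U\,\Hd\lfloor_{\partial^*U}.
\]
The remaining claims follow from this identity, because $\theta$ is integer
valued.
\end{proof}

Take a countable family of small geodesic balls that is a base of the topology.
By a diagonal argument, we may assume that for each of them, $u_i$ is either
stable in the ball of twice the radius for all large $i$, or unstable there for
all large $i$. In the first case we call the ball \emph{good}. A function $u_i$
cannot be unstable in more than $\Lambda$ disjoint open sets. Therefore
\begin{equation}\label{cover}
\text{the good balls cover $M$ up to at most $\Lambda$ points.}
\end{equation}

\begin{lemma}\label{weights}
Let $O$ be a good ball. Then $\int_O\phi(x,N)\,dm_3\to\widetilde V(\phi)$ for
all $\phi\in C_c(TO)$. Moreover, along a subsequence,
\[
\int_O\phi(x,N)(1+|\nabla^2r|)\,dm_3\to\widetilde A(\phi)
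\qquad\text{for all }\phi\in C_c(TO),
\]
where $\widetilde A$ is a finite measure which is absolutely continuous with
respect to $\widetilde V$.
\end{lemma}

\begin{proof}
Set
\[
\Theta(s):=\int_{-1}^s\Big(\frac{15}{16}(1-\tau^2)^2-\frac34(1-\tau^2)\Big)d\tau .
\]
Then $\Theta(\pm1)=\Theta'(\pm1)=0$, so that $|\Theta(\varphi)|\le Cb^2$. For
$\phi\in C^1_c(TO)$, \eqref{grad} gives
\[
\int_O\phi(x,N)|N|^2\,d(m_3-m_2)=\int_O\phi(x,N)N\cdot\nabla\Theta(\varphi)\,dx
=-\int_O\Theta(\varphi)\dv\big(\phi(x,N)N\big)dx .
\]
The last integral is bounded by $C\e\int_O(1+|\nabla^2r|)\,dm_2$, which tends to
$0$ by \eqref{est3}. In view of \eqref{energy}, this proves the first claim. The
limit $\widetilde A$ exists along a subsequence by \eqref{est3}. The
Cauchy--Schwarz inequality gives
$|\widetilde A(\phi)|\le C\widetilde V(\phi^2)^{1/2}$, and hence
$\widetilde A\ll\widetilde V$.
\end{proof}

\subsection{First variation}
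The next proposition expresses that the layers with a given orientation satisfy
the equation of prescribed mean curvature by themselves.

\begin{proposition}\label{firstvar}
Let $O$ be a good ball and $e$ a smooth vector field on $M$. There is $C>0$ such
that
\begin{equation}\label{fv}
\Big|\int\gamma(\nu\cdot e)\Big(\dv_\nu X+\frac32f\,\nu\cdot X\Big)d\widetilde V\Big|
\le C\int|X|\,|\gamma'(\nu\cdot e)|\,d\widetilde A
\end{equation}
for all $\gamma\in C^1(\R)$ and all $C^1$ vector fields $X$ with compact support
in $O$.
\end{proposition}

\begin{proof}
Let $\kappa\in C^1_c([0,3))$ satisfy $0\le\kappa\le1$ and $\kappa=1$ on $[0,2]$.
Set
\[
\chi:=\gamma(N\cdot e)\,\kappa(|N|),\qquad\Phi:=\chi X .
\]
Then $|N|\le3$ on $\spt\Phi$, and $|\nabla\Phi|\le C(1+|\nabla^2r|)$. In this
proof the terms $O(\e)$ may depend on $\gamma$ and $X$.

The vector field $|N|^2\Phi-(N\cdot\Phi)N$ is orthogonal to $\nabla b$. So the
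integral of its divergence with respect to $m_3$ is zero. Since
$\nabla_NN=\frac12\nabla|N|^2$, this means
\begin{equation}\label{identity}
\int\big(|N|^2\dv\Phi-N\cdot\nabla_N\Phi\big)dm_3
=\int(N\cdot\Phi)\Delta r\,dm_3-\frac12\int\Phi\cdot\nabla|N|^2\,dm_3 .
\end{equation}
By \eqref{est2}, the first term on the right is
$-\int\lambda\,N\cdot\Phi\,dm_3+O(\e)$. For the second term, \eqref{coef},
\eqref{grad}, and an integration by parts give
\[
\int\Phi\cdot\nabla|N|^2\,dm_3
=-\int w\dv\Phi\,dm_3+\frac6\e\int w\varphi\,N\cdot\Phi\,dm_3+O(\e).
\]
The last integral, with its factor $6/\e$, is $O(\e)$ by \eqref{est1}. Since
$|w|\le C$ on $\spt\Phi$, \eqref{est1} and \eqref{est3} also give
\[
\Big|\int w\dv\Phi\,dm_3\Big|
\le C\Big(\int_O|w|\,dm_3\Big)^{\frac12}
\Big(\int_O(1+|\nabla^2r|^2)\,dm_3\Big)^{\frac12}=O(\e).
\]
Expanding the left hand side of \eqref{identity}, we arrive at
\begin{multline*}
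\int\chi\big(|N|^2\dv X-N\cdot\nabla_NX+\lambda\,N\cdot X\big)dm_3\\
=-\int\big(|N|^2X-(N\cdot X)N\big)\cdot\nabla\chi\,dm_3+O(\e).
\end{multline*}
By Lemma \ref{weights} and \eqref{coef}, the left hand side converges to the
integral on the left of \eqref{fv}. The part of $\nabla\chi$ which contains
$\kappa'$ is supported in $\{2\le|N|\le3\}$. The $m_3$-measure of this set tends
to $0$ by \eqref{energy}, so this part gives no contribution in the limit, by
\eqref{est3}. The other part is bounded by
$C\kappa(|N|)|\gamma'(N\cdot e)|(1+|\nabla^2r|)$, with $C$ independent of
$\gamma$ and $X$. Lemma \ref{weights} now yields \eqref{fv}.
\end{proof}

\subsection{Exclusion of opposite orientations}

\begin{proposition}\label{opposite}
We have $\theta^+\theta^-f=0$ $\Hd$-a.e. on $\Sigma$.
\end{proposition}

\begin{proof}
By \eqref{cover}, it suffices to work in a good ball $O$. Fix a smooth vector
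field $e$. For $t>0$, let $V_{e,t}$ be the varifold in $O$ given by
\[
V_{e,t}(\phi):=\int_{\{\nu\cdot e>t\}}\phi(x,\nu^\perp)\,d\widetilde V .
\]
At a point of $\Sigma$ with $n\cdot e\neq0$, let $\nu_e$ be the one of $\pm n$
which satisfies $\nu_e\cdot e>0$. Then $V_{e,t}$ is rectifiable and is carried
by $\{x\in\Sigma\cap O:|n\cdot e|>t\}$. Its density is $\theta^+$ where
$\nu_e=n$, and $\theta^-$ where $\nu_e=-n$. Hence $2V_{e,t}$ is integral.

We compute its first variation for a.e. $t$. Since
$\widetilde A\ll\widetilde V$, the measure $\widetilde A$ is concentrated on
$\{(x,\pm n(x)):x\in\Sigma\}$. Disintegrate $\widetilde A$ with respect to the
function $\nu\cdot e$, and apply the Lebesgue differentiation theorem to a
countable dense set of test functions. For a.e. $t>0$ we obtain a finite measure
$A_t$, concentrated on $\Sigma_t:=\{x\in\Sigma:|n\cdot e|=t\}$, such that
\[
\lim_{\tau\downarrow0}\frac1\tau\int_{\{|\nu\cdot e-t|<\tau\}}\phi(x)\,d\widetilde A
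=\int\phi\,dA_t\qquad\text{for all }\phi\in C_c(O).
\]
The sets $\Sigma_t$ are disjoint, so $\mu(\Sigma_t)=0$ except for countably many
$t$. Fix $t$ with both properties. In \eqref{fv}, take $\gamma$ with $\gamma=0$
on $(-\infty,t-\tau]$, $\gamma=1$ on $[t+\tau,\infty)$, and
$0\le\gamma'\le1/\tau$. Letting $\tau\downarrow0$, we find
\[
\Big|\delta V_{e,t}(X)+\frac32\int f\,\nu_e\cdot X\,d\|V_{e,t}\|\Big|
\le C\int|X|\,dA_t .
\]
Thus $\delta V_{e,t}$ is a Radon measure. Since $A_t$ is singular with respect
to $\mu$, the mean curvature vector of $V_{e,t}$ is $\frac32f\nu_e$.

The same argument for $-e$ shows that, for a.e. $t>0$, the mean curvature vector
of $V_{-e,t}$ is $-\frac32f\nu_e$. Both varifolds have positive density on
\[
\{x\in\Sigma\cap O:\theta^+\theta^->0,\ |n\cdot e|>t\}.
\]
By Proposition \ref{menne}, their mean curvature vectors agree $\Hd$-a.e. on
this set. Hence $f=0$ $\Hd$-a.e. there. To finish the proof, let $t\downarrow0$,
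and let $e$ run through finitely many vector fields which span every tangent
space of $M$.
\end{proof}

\section{Proofs of main theorems}

\begin{proof}[Proof of Theorem \ref{main1}]
By Proposition \ref{opposite}, one of $\theta^+$ and $\theta^-$ vanishes at
$\Hd$-a.e. point of $\Sigma\cap\{f\neq0\}$. At such a point \eqref{theta} gives
$\theta=|\theta^+-\theta^-|=\chi_{\partial^*U}$. Since
$\Hd(\partial^*U\setminus\Sigma)=0$, the theorem follows.
\end{proof}

We turn to Theorem \ref{main2}, and assume $d\geq3$. We modify $W$ outside
$[-2,2]$ so that it remains smooth and even and satisfies $4\le W''\le C$
outside $[-1,1]$. Fix $\alpha\in(0,1)$, a function $\omega\in C^\infty(M)$, and
a smooth even function $\psi:\R\to[0,1]$ with $\psi(0)=0$ and $\psi(s)=1$ for
$|s|\geq1$. The function $\omega$ will be chosen later. For $\delta\in[0,1]$ and
$u\in H^1(M)$, define
\begin{equation}\label{pen}
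F_{\e,\delta}(u):=E_\e(u)+\frac1{2\e^\alpha}\Big(\int_Mu\,dx\Big)^2
-\delta\,\psi\Big(\int_M\omega u\,dx\Big).
\end{equation}
The second term is a penalty of the same type as in \eqref{tak}. The last term
is needed only in the proof of (b).

The functional $F_{\e,\delta}$ is even, coercive, and of class $C^2$. Its
gradient is a compact perturbation of a multiple of the identity. Hence it
satisfies the Palais--Smale condition, and its Hessians are Fredholm operators.
A critical point $u$ is smooth and solves \eqref{ac} with
\begin{equation}\label{force}
f=f^0+\sigma\delta\,\psi'\Big(\int_M\omega u\,dx\Big)\omega,\qquad
f^0:=-\frac\sigma{\e^\alpha}\int_Mu\,dx .
\end{equation}
The Hessian of $F_{\e,\delta}$ at $u$ agrees with $Q_u/\sigma$ on a subspace of
codimension at most two. So $\ind(u)$ exceeds the Morse index of $u$ for
$F_{\e,\delta}$ by at most two.

\begin{lemma}\label{multiplier}
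Let $\e_i\to0$, and let $u_i$ be critical points of $F_{\e_i,\delta_i}$ with
bounded values and bounded Morse indices. Then, along a subsequence, \eqref{ass}
holds for some $\Lambda$, $|u_i|\le2$, and the set $U$ of Proposition
\ref{known} satisfies $|U|=|M|/2$. Moreover, the penalty term in \eqref{pen}
tends to $0$.
\end{lemma}

\begin{proof}
The energies and the penalty terms are bounded. By the compactness theorem of
\cite{Mo}, a subsequence converges in $L^1(M)$ to $2\chi_U-1$. Since
$\int_Mu_i\,dx\to0$, we have $|U|=|M|/2$. In particular $\chi_U$ is not
constant, so there is a smooth vector field $X$ with $\int_U\dv X\,dx\neq0$.
Multiplying \eqref{ac} by $X\cdot\nabla u_i$ and integrating, we obtain
\[
\int_Mu_i\dv(f_iX)\,dx=\sigma\int_M\dv X\,d\mu_i
-\e_i\int_M\nabla u_i\cdot\nabla_{\nabla u_i}X\,dx .
\]
The right hand side is bounded, $f_i-f_i^0$ is bounded in $C^1(M)$, and
$\int_Mu_i\dv X\,dx\to2\int_U\dv X\,dx$. Therefore $f_i^0$ is bounded, and
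\eqref{ass} holds. The maximum principle gives $|u_i|\le1+C\e_i$, so the
modification of $W$ plays no role. The penalty term equals
$\e_i^\alpha(f_i^0)^2/(2\sigma^2)$, which tends to $0$.
\end{proof}

\begin{proposition}\label{limit}
In the situation of Lemma \ref{multiplier}, suppose also that
$\delta_i\psi'(\int_M\omega u_i\,dx)\to0$. Then, along a subsequence, $U$ is a
half-volume CMC set with some mean curvature $H$, and
$L:=\lim E_{\e_i}(u_i)$ exists. Moreover, the following hold.
\begin{enumerate}
\item If $H\neq0$, then $L=\Hd(\partial^*U)$.
\item If $H=0$, then $V$ is stationary with mass $L$, and $\spt\mu$ is a minimal
hypersurface which contains $\partial U$. If $\spt\mu$ is connected, then $L$ is
a positive integer multiple of $\Hd(\partial^*U)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{force} and Lemma \ref{multiplier}, we may assume that $f_i$ converges
smoothly to a constant $f$. We have $L=\mu(M)$. If $f\neq0$, then $U$ is a CMC
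set with $H=\frac32f$ by Proposition \ref{regularity}, and Theorem \ref{main1}
gives (1).

Let $f=0$. By Proposition \ref{regularity}, $\spt\mu$ is a minimal hypersurface,
and by Lemma \ref{oriented} it contains $\partial U\neq\emptyset$. It has
finitely many components, by the monotonicity formula. Each component has a
connected regular part, by Proposition \ref{connected}, and $\theta$ is constant
on it, by the constancy theorem. Near a regular point, $\chi_U$ is constant on
each side of $\spt\mu$. Hence $\partial U$ is a union of components of
$\spt\mu$, and $U$ is a CMC set with $H=0$. If there is only one component, then
$\mu=\theta\,\Hd\lfloor_{\partial^*U}$ with a constant $\theta\in\N$.
\end{proof}

Let $\mathcal F_p$ be the family of symmetric sets defined before Proposition
\ref{minmax}, and put
\[
c_\e(p):=\inf_{K\in\mathcal F_p}\max_KE_\e,\qquad
c_{\e,\delta}(p):=\inf_{K\in\mathcal F_p}\max_KF_{\e,\delta}.
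\]
We apply Proposition \ref{minmax}(1) to the linear functionals $\int_Mu\,dx$ and
$\int_M\omega u\,dx$. Since $\psi\geq0$ and $\psi(0)=0$, we obtain
\begin{gather}
c_\e(p)\le c_{\e,0}(p)\le c_\e(p+1),\label{inter1}\\
c_{\e,0}(p)\le c_{\e,\delta}(p+1)\le c_{\e,0}(p+1).\label{inter2}
\end{gather}

\begin{proof}[Proof of Theorem \ref{main2}]
By \eqref{inter1}, Proposition \ref{minmax}(2), and a diagonal argument, there
is a sequence $\e_i\to0$ such that
\[
\ell_p:=\lim_{i\to\infty}c_{\e_i,0}(p)
\]
exists for every $p$ and satisfies $C^{-1}p^{1/d}\le\ell_p\le Cp^{1/d}$. The
sequence $\ell_p$ is non-decreasing and does not depend on $\omega$. Note that
$F_{\e,\delta}(0)=|M|/(2\sigma\e)\to\infty$ as $\e\to0$. So for fixed $p$,
Proposition \ref{minmax}(3) applies to $F_{\e_i,\delta}$ for all large $i$ and
all $\delta\in[0,1]$.

First we prove (a). Let $u_i$ be a critical point of $F_{\e_i,0}$ at the level
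$c_{\e_i,0}(p)$, with Morse index at most $p$. By Lemma \ref{multiplier},
$E_{\e_i}(u_i)\to\ell_p$ along a subsequence. Hence (a) follows from Proposition
\ref{limit}.

Next we prove (b). Suppose that $U^1,\dots,U^J$ are all the half-volume CMC
sets, and put
\[
\mathcal L:=\{m\,\Hd(\partial^*U^j):m\in\N,\ 1\le j\le J\}.
\]
By the hypothesis of (b), every number $L$ which arises in Proposition
\ref{limit} belongs to $\mathcal L$. In particular $\ell_p\in\mathcal L$ for all
$p$. The set $\mathcal L$ has at most $C\ell_p\le Cp^{1/d}$ elements in
$(0,\ell_p]$. Therefore $\ell_p=\ell_{p+1}$ for some $p$, which we now fix.

A vector space is not a finite union of proper subspaces. So we can choose
$\omega\in C^\infty(M)$ such that
\begin{equation}\label{omega}
\Big|\int_M\omega\,(2\chi_{U^j}-1)\,dx\Big|\geq2\qquad\text{for } j=1,\dots,J .
\end{equation}
For $\delta\in(0,1]$ and large $i$, let $u_{i,\delta}$ be a critical point of
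$F_{\e_i,\delta}$ at the level $c_{\e_i,\delta}(p+1)$, with Morse index at most
$p+1$. By \eqref{inter2} and $\ell_p=\ell_{p+1}$,
\begin{equation}\label{level}
F_{\e_i,\delta}(u_{i,\delta})\to\ell_p\qquad\text{as } i\to\infty,
\text{ uniformly in }\delta .
\end{equation}
We claim that there is $\delta_0\in(0,1)$ such that, for each
$\delta\in(0,\delta_0)$,
\begin{equation}\label{away}
\Big|\int_M\omega\,u_{i,\delta}\,dx\Big|>1\qquad\text{for all large } i .
\end{equation}
If not, there are $\delta_l\to0$ and $i_l\to\infty$ with
$|\int_M\omega\,u_{i_l,\delta_l}\,dx|\le1$. Proposition \ref{limit} applies to
this sequence. Hence a subsequence converges in $L^1(M)$ to $2\chi_{U^j}-1$ for
some $j$. This contradicts \eqref{omega}, and the claim is proved.

Fix $\delta\in(0,\delta_0)$. By \eqref{away}, we have $\psi=1$ and $\psi'=0$ at
$\int_M\omega\,u_{i,\delta}\,dx$ for large $i$. Thus Proposition \ref{limit}
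applies to $\{u_{i,\delta}\}_i$. By \eqref{level} and Lemma \ref{multiplier},
the limit of the energies is $L=\ell_p+\delta$. Therefore $\mathcal L$ contains
the interval $(\ell_p,\ell_p+\delta_0)$. This is impossible, since $\mathcal L$
is countable. This proves (b).

Finally we prove (c). If $\Ric>0$, every minimal hypersurface is connected, by
Proposition \ref{connected}. If $d\le7$, the boundary of a CMC set with $H=0$ is
smooth and embedded. By Proposition \ref{generic}, for a residual set of metrics
there is no such set of half volume. Then the hypothesis of (b) holds trivially,
and (a2) cannot occur.
\end{proof}

\section{Appendix}

We first state the results from the literature that were used above.

\begin{proposition}[See \cite{Me}]\label{menne}
Let $V^1$ and $V^2$ be integral varifolds in an open subset of $M$ whose first
variations are Radon measures. Then their mean curvature vectors agree
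$\Hd$-a.e. on the set where both densities are positive.
\end{proposition}

Indeed, Menne proves that such a varifold in a Euclidean space, of any
codimension, is covered up to a null set by countably many $C^2$ submanifolds,
and that its mean curvature agrees a.e. with theirs. Two $C^2$ submanifolds of
the same dimension have the same tangent spaces and mean curvature a.e. on their
intersection. To pass to $M$, embed it isometrically in a Euclidean space. This
adds to the mean curvature a bounded term which depends only on the point and
the tangent space.

\begin{proposition}[See {\cite[Theorem 4.1]{BW}}, and \cite{TW,Gu} for
$f_i=0$]\label{regularity}
Let $d\geq3$. Assume \eqref{ass}, and let $U$, $V$, and $\mu$ be as in
Proposition \ref{known}. Suppose that $0<|U|<|M|$ and that $f_i$ converges in
$C^2(M)$ to a constant $f$.
\begin{enumerate}
\item If $f=0$, then $V$ is stationary, and $\spt\mu$ is a minimal hypersurface
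in the sense of Definition \ref{defcmc}.
\item If $f\neq0$, then $U$ is a CMC set with mean curvature $\frac32f$.
Moreover, $V$ is the sum of the unit density varifold of $\partial^*U$ and a
possibly zero stationary varifold with even multiplicity.
\end{enumerate}
\end{proposition}

This proposition is not used in the proof of Theorem \ref{main1}.

\begin{proposition}[See \cite{Il2} and {\cite[Section 2]{Zh}}]\label{connected}
The regular part of a connected minimal hypersurface is connected. If $\Ric>0$,
then any two minimal hypersurfaces intersect, and hence every minimal
hypersurface is connected.
\end{proposition}

For a compact set $K=-K$ in $H^1(M)\setminus\{0\}$, let $\Ind(K)$ be the
$\mathbb Z_2$-cohomological index of Fadell and Rabinowitz, normalized by
$\Ind(\mathbb S^{m-1})=m$. Let $\mathcal F_p$ be the family of such sets with
$\Ind(K)\geq p+1$.

\begin{proposition}[See \cite{FR}, {\cite[Section 3]{GG}}, and
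{\cite[Chapter 10]{Gh}}]\label{minmax}
The following hold.
\begin{enumerate}
\item If $K\in\mathcal F_{p+1}$ and $T$ is a continuous linear functional on
$H^1(M)$, then $K\cap\ker T\in\mathcal F_p$.
\item There is $C>0$ such that, for all $p\in\N$,
\[
C^{-1}p^{1/d}\le\liminf_{\e\to0}c_\e(p)\le\limsup_{\e\to0}c_\e(p)\le Cp^{1/d}.
\]
\item Let $F$ be an even $C^2$ functional on $H^1(M)$ which is bounded from
below, satisfies the Palais--Smale condition, and has Fredholm Hessians at its
critical points. If $c:=\inf_{K\in\mathcal F_p}\max_KF<F(0)$, then $F$ has a
critical point at the level $c$ with Morse index at most $p$.
\end{enumerate}
\end{proposition}

A statement like the next one is used in \cite{MZ2}. We include a proof for
completeness.

\begin{proposition}\label{generic}
For a residual set of smooth metrics on $M$, no set of half volume has a smooth
embedded minimal boundary.
\end{proposition}

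\begin{proof}
For $A\in\N$ and a metric $g$, let $\mathcal S_A(g)$ be the family of sets $U$
with the following properties. The boundary $\partial U$ is non-empty, smooth,
embedded, and $g$-minimal. Its area and the norm of its second fundamental form
are at most $A$. Every normal geodesic of length $1/A$ issuing from $\partial U$
realizes the distance to $\partial U$. If $g_l\to g$ smoothly and
$U_l\in\mathcal S_A(g_l)$, then a subsequence converges smoothly, with
multiplicity one, to an element of $\mathcal S_A(g)$. Hence the set
$\mathcal G_A$ of metrics $g$ for which no element of $\mathcal S_A(g)$ has half
volume is open.

We show that $\mathcal G_A$ is dense. By White's theorem \cite{Wh}, it suffices
to approximate a metric $g$ for which no closed embedded minimal hypersurface
has a non-trivial Jacobi field. Then the elements of $\mathcal S_A(g)$ are
isolated among sets with $g$-minimal boundary, and so they are finite in number.
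Take a closed ball $B$ disjoint from their boundaries, and a smooth function
$\phi\geq0$, $\phi\not\equiv0$, supported in $B$. Put $g_s:=(1+s\phi)g$. For
small $s>0$, any $U\in\mathcal S_A(g_s)$ is smoothly close to an element of
$\mathcal S_A(g)$. So $\partial U$ misses $B$ and is $g$-minimal, and therefore
$U\in\mathcal S_A(g)$. For each of these finitely many sets, $B$ lies in $U$ or
in $M\setminus U$. Hence the difference of the $g_s$-volumes of $U$ and
$M\setminus U$ is strictly monotone in $s$, and it is not zero for small $s>0$.
Thus $g_s\in\mathcal G_A$ for small $s>0$. The set $\bigcap_A\mathcal G_A$ has
the required property.
\end{proof}

\end{document}
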